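\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}

\numberwithin{equation}{section}

\begin{document}

\title[The average area ratio in higher dimensions]{Gromov's average area ratio conjecture fails in dimensions at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}


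\dedicatory{Scalar curvature, average area ratio, torical symmetrization}

\begin{abstract}
We prove that every closed hyperbolic manifold $(N^n,g_0)$ with $n\geq 4$ carries metrics with scalar curvature $R_g\geq -n(n-1)$ whose average area ratio with respect to $g_0$ is arbitrarily small. This disproves, in all dimensions $n\geq4$, a conjecture of Gromov which is known to hold for $n=3$ and near $g_0$. In fact, the length distortion of $g$ can be made arbitrarily small in $L^q$ for any $q<n-1$. For $4\leq n\leq 7$ we show by dimension reduction that the exponent $n-1$ cannot be reached in general. On $\Hy^n$ itself, $n\geq 3$, we construct complete metrics with $R_g\geq -n(n-1)$ which receive proper maps of degree one from the hyperbolic metric with arbitrarily small Lipschitz constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A positive lower bound on the scalar curvature prevents a sphere from being enlarged. By Llarull's theorem \cite{Llarull}, this is true even if size is measured only by areas of surfaces. For a hyperbolic manifold one expects the opposite effect: the bound $R_g\geq -n(n-1)$ should prevent the metric from being shrunk. In this paper we ask for which $k$ this effect is seen by $k$-dimensional volumes.

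Let $(N^n,g_0)$ be a closed manifold of constant curvature $-1$, and let $g$ be another metric on $N$. For a $k$-plane $P\subset T_xN$, let $J_g(P)$ be the $g$-volume of a $g_0$-unit cube in $P$. Put
\[
\mathcal{A}_k(g)=\int_{\Gr_k(N)}J_g(P)\,d\mu(P),
\]
where $\mu$ is the Liouville probability measure of $g_0$ on the bundle of $k$-planes. The inequality $\mathcal{A}_n(g)\geq 1$ is the subject of Schoen's volume conjecture \cite{Schoen}. The number $\mathcal{A}_2(g)$ is the \emph{average area ratio}, introduced by Gromov in \cite{GromovPlateau}. He proved that $\mathcal{A}_2(g)\geq 1/3$ when $n=3$ and $R_g\geq -6$, and he proposed the following sharp statement.

\begin{conjecture}[Gromov \cite{GromovPlateau}, see also \cite{LoweNeves,Jiang}]\label{conj}
If $n\geq 3$ and $R_g\geq -n(n-1)$, then $\mathcal{A}_2(g)\geq 1$.
\end{conjecture}

The conjecture is usually formulated for maps of nonzero degree to $N$. We have stated the case of the identity map, which is enough for a counterexample. Lowe and Neves \cite{LoweNeves} proved it for $n=3$ by means of the Ricci flow. In higher dimensions, Jiang \cite{Jiang} proved it for metrics close to $g_0$.

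Write $|g|(x)$ for the largest eigenvalue of $g$ with respect to $g_0$ at $x$. Then $J_g(P)\leq |g|^{k/2}$ for every $k$-plane $P$. Our main result is the following.

\begin{theorem}\label{flexible}
Let $(N^n,g_0)$ be a closed hyperbolic manifold, $n\geq 3$. For any $1\leq q<n-1$ and $\epsilon>0$, there is a smooth metric $g$ on $N$ with
\[
R_g\geq -n(n-1),\qquad \Vol(N,g)\leq (1+\epsilon)\Vol(N,g_0),\qquad \int_N|g|^{q/2}\,dV_{g_0}<\epsilon .
\]
\end{theorem}

The value $q=2$ is allowed exactly when $n\geq4$. Thus Conjecture \ref{conj} fails on every closed hyperbolic manifold of dimension at least four, and it cannot be repaired by replacing $1$ with a smaller positive constant. More precisely:

\begin{corollary}\label{counterexample}
Let $(N^n,g_0)$ be a closed hyperbolic manifold, $n\geq 4$. For any $\epsilon>0$, there is a smooth metric $g$ with $R_g\geq -n(n-1)$ such that, for all $1\leq k\leq n-2$,
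\begin{enumerate}[(1)]
\item $\mathcal{A}_k(g)<\epsilon$;
\item every smooth map $f$ from a closed $k$-manifold to $N$ is homotopic to a map $f'$ with $\Vol_g(f')\leq \epsilon\Vol_{g_0}(f)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The metrics in Corollary \ref{counterexample} are far from $g_0$, so there is no conflict with the local theorem of \cite{Jiang}. Part (2) shows that the failure does not depend on a parametrization: one metric shrinks the least areas of all homotopy classes of surfaces at once.
\end{remark}

In dimension three, surfaces are also hypersurfaces. This suggests the following replacement for Conjecture \ref{conj}.

\begin{problem}\label{codimone}
Does $R_g\geq -n(n-1)$ imply $\mathcal{A}_{n-1}(g)\geq 1$?
\end{problem}

We do not settle Problem \ref{codimone}. We do extend Gromov's estimate $1/3$ to hypersurfaces in a class of manifolds of higher dimension.

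\begin{theorem}\label{rigid}
Let $4\leq n\leq 7$. There is a constant $c_n>0$, with $c_4=2^{-3/2}$, for which the following holds. Let $(N^n,g_0)$ be a closed hyperbolic manifold containing infinitely many closed immersed totally geodesic hypersurfaces. Then every metric $g$ on $N$ with $R_g\geq -n(n-1)$ satisfies $\mathcal{A}_{n-1}(g)\geq c_n$.
\end{theorem}

Closed arithmetic manifolds defined by quadratic forms satisfy this hypothesis, and they exist in every dimension. Hence, for $4\leq n\leq 7$, the ranges $q<n-1$ in Theorem \ref{flexible} and $k\leq n-2$ in Corollary \ref{counterexample} are optimal.

On a closed hyperbolic manifold, a metric with $R_g\geq -n(n-1)$ cannot be uniformly small, because its volume is bounded from below (see Theorem \ref{input}). The noncompact case is different. The next theorem shows that hyperbolic space has no Schwarz lemma for scalar curvature, even in dimension three.

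\begin{theorem}\label{noncompact}
Let $n\geq 3$ and $\epsilon>0$. There is a complete metric $g$ on $\Hy^n$, bi-Lipschitz to the hyperbolic metric $g_0$ and with $R_g\geq -n(n-1)$, and there is a smooth proper $\epsilon$-Lipschitz map $(\Hy^n,g_0)\to(\Hy^n,g)$ of degree one.
\end{theorem}

Our lower bound for hypersurfaces follows the argument of Hao, Shi and Sun \cite{HSS}. They pass to a stable slice of low dimension and record its stability as a scalar curvature bound for a warped product over the slice. This is the torical symmetrization of Fischer-Colbrie and Schoen \cite{FS} and of Gromov and Lawson \cite{GL}. They then apply a theorem which is available on the slice. We prove Theorem \ref{rigid} in this way, with a volume estimate in place of their Dirac operator. For $n=4$ the estimate comes from Perelman's work, which Chen and Jin \cite{ChenJin} used similarly for hypersurfaces in $M^3\times\mathbb{S}^1$. For $n\geq5$ it comes from the recent preprint \cite{OpenAI}. The other results of this paper do not depend on these estimates.

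For Theorem \ref{flexible}, we use a warping construction. Over a two-dimensional disc, an arbitrarily small amount of extra Gaussian curvature allows the remaining $n-2$ directions to be warped by an arbitrarily small factor. The resulting metrics are not new. They are the drawstrings of Kazaras and Xu \cite{KX}, which were preceded by examples of Lee, Naber and Neumayer \cite{LNN}. Kazaras, Song and Xu \cite{KSX} used drawstrings to disprove the entropy conjecture of Agol, Storm and Thurston. We give a short proof of the version that we need in Proposition \ref{drawstring}.

We place drawstrings along the $(n-2)$-skeleton of a triangulation. This alone hardly changes $\mathcal{A}_k$. The new step is to pull the metric back by a diffeomorphism which presses almost all of $N$ against the skeleton. Such diffeomorphisms approximate the projections of Federer and Fleming \cite{FF}; White \cite{White} used retractions to skeleta in a related way to study infima of energies. The projection to the $(n-2)$-skeleton is singular along a graph, so its derivative lies in $L^q$ for $q<n-1$. This is where the exponent comes from.

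For Theorem \ref{noncompact}, we move a horosphere through $\Hy^n$ so that each of its points rises only while it lies on a drawstring. A horizontal rescaling then makes the remaining derivatives small.

Section \ref{tools} contains the volume estimate for stable hypersurfaces, the proof of Proposition \ref{drawstring}, and a lemma on radial projections. The theorems are proved in Section \ref{proofs}.

\section{Minimal hypersurfaces, warped products and radial projections}\label{tools}

\subsection{Stable minimal hypersurfaces}
Let $\|\Sigma\|$ denote the simplicial volume of a closed oriented manifold $\Sigma$, and let $v_d$ be the volume of the regular ideal simplex in $\Hy^d$. We use two standard facts from \cite{GromovVolume}. A closed oriented hyperbolic $d$-manifold $Z$ has $\|Z\|=\Vol(Z)/v_d$. If there is a map $\Sigma\to Z$ of degree $k$, then $\|\Sigma\|\geq |k|\,\|Z\|$. We also use the following result, in which $R^-=\max\{-R,0\}$.

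\begin{theorem}[Theorem 1.1 in \cite{OpenAI}]\label{input}
For $d\geq3$ there is $a_d>0$ such that every closed connected oriented Riemannian $d$-manifold $(\Sigma,h)$ satisfies
\[
\int_\Sigma (R_h^-)^{d/2}\,dV_h\geq a_d\|\Sigma\|.
\]
\end{theorem}

For $d=3$ one can take $a_3=6^{3/2}v_3$, by the computation of the nonpositive Yamabe invariants of three-manifolds that follows from Perelman's work; see \cite{Anderson,KL}.

\begin{lemma}\label{stable}
Let $n\geq4$, and let $\Sigma$ be a closed connected oriented two-sided stable minimal hypersurface in $(M^n,g)$. If $R_g\geq -n(n-1)$ along $\Sigma$, then
\[
\Vol_g(\Sigma)\geq \big(n(n-1)\big)^{-(n-1)/2}a_{n-1}\|\Sigma\| .
\]
\end{lemma}

\begin{proof}
The Jacobi operator $-\Delta_\Sigma+\frac12(R_\Sigma-R_g-|A_\Sigma|^2)$ is nonnegative. Let $u>0$ be its first eigenfunction. The metric $g|_\Sigma+u^2d\theta^2$ on $\Sigma\times\mathbb{S}^1$ has scalar curvature
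\[
R_\Sigma-2u^{-1}\Delta_\Sigma u\geq R_g+|A_\Sigma|^2\geq -n(n-1).
\]
Put $d=n-1$ and $h=u^{2/(d-1)}g|_\Sigma$. Then
\[
R_h=u^{-\frac{2}{d-1}}\Big(R_\Sigma-2\frac{\Delta_\Sigma u}{u}+\frac{d}{d-1}\frac{|\nabla u|^2}{u^2}\Big)\geq -n(n-1)u^{-\frac2{d-1}} .
\]
Hence $\int_\Sigma(R_h^-)^{d/2}dV_h\leq (n(n-1))^{d/2}\Vol_g(\Sigma)$, and Theorem \ref{input} gives the claim.
\end{proof}

\subsection{Warping over a surface}
The following proposition is a version of the construction in \cite{KX}.

\begin{proposition}\label{drawstring}
Let $n\geq3$, and let $Y\subset(\Hy^n,g_0)$ be a complete totally geodesic submanifold of codimension two. Let $v\in C_c^\infty(Y)$ satisfy $-L\leq v\leq0$, and let $U$ be a neighborhood of $\supp v$ in $\Hy^n$. Then there is a sequence of smooth metrics $g_j$ on $\Hy^n$ such that
\begin{enumerate}[(1)]
\item $g_j=g_0$ outside a fixed compact subset of $U$;
\item $g_j=e^{2v}g_0$ on vectors tangent to $Y$;
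\item $e^{-2L}g_0\leq g_j\leq 2e^{2(n-2)L}g_0$, and $g_j\to g_0$ pointwise outside $Y$;
\item $R_{g_j}\geq -n(n-1)-o(1)$ uniformly as $j\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m=n-2$ and $h=g_0|_Y$, and let $D\subset\R^2$ be the unit disc. The normal exponential map of $Y$ identifies $\Hy^n$ with $D\times Y$ in such a way that
\[
g_0=e^{2a_0}|dz|^2+e^{2b_0}h,\qquad e^{a_0}=\frac{2}{1-|z|^2},\qquad e^{b_0}=\frac{1+|z|^2}{1-|z|^2}.
\]
For arbitrary functions $a,b$ of $(z,x)\in D\times Y$, the metric $e^{2a}|dz|^2+e^{2b}h$ has scalar curvature
\begin{equation}\label{scalar}
R=e^{-2a}\Big(-2\Delta_z(a+mb)-m(m+1)|\nabla_zb|^2\Big)+e^{-2b}E,
\end{equation}
where
\begin{align*}
E={}&R_h-2(m-1)\Delta_hb-(m-1)(m-2)|\nabla_hb|^2\\
&-4\Delta_ha-6|\nabla_ha|^2-4(m-2)\langle\nabla_ha,\nabla_hb\rangle .
\end{align*}
Indeed, invariance under rotations of the $z$-plane excludes terms with exactly one $z$-derivative. The terms with two $z$-derivatives are found by freezing $x$ in $a$ and $b$, and the others by freezing $z$. In both cases the metric is a warped product. Note that $E$ contains no $z$-derivatives.

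\emph{Step 1: a cutoff function and its potential.}
Fix a smooth function $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. Define
\[
w_j(z)=\eta\Big(\frac1j\log\log\frac1{|z|}-1\Big)\quad\text{for }0<|z|<1,\qquad w_j(0)=1 .
\]
This function is smooth, equals $1$ near $0$, and is supported in $\{|z|\leq r_j\}$, where $r_j=\exp(-e^j)$. Its gradient is supported where $j\leq\log\log(1/|z|)\leq 2j$, and $|\nabla w_j|\leq C/(j|z|\log(1/|z|))$. Therefore
\[
\int_D|\nabla w_j|^2\log\frac1{|z|}\,dz\leq \frac Cj .
\]
Choose a smooth radial function $0\leq\zeta_j\leq1$ which equals $1$ on $\{|z|\leq r_j\}$ and is supported in $\{|z|\leq 2r_j\}$. Put $\varrho_j=\zeta_j+|\nabla w_j|^2$ and
\[
P_j(z)=\frac1{2\pi}\int_D\varrho_j(z')\log\frac{1}{\max\{|z|,|z'|\}}\,dz' .
\]
Since $\varrho_j$ is radial, $P_j$ is its logarithmic potential. Thus $P_j$ is smooth and $-\Delta_zP_j=\varrho_j$. Moreover, $0\leq P_j\leq P_j(0)\leq C/j$ on $D$. For $|z|\geq 2r_j$ we have $P_j=M_j\log(1/|z|)$, where $M_j\to0$.

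Choose $\chi\in C^\infty_c(Y)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\supp v$, and choose $0<s<1/2$, such that $\{|z|\leq s\}\times\supp\chi\subset U$. Let $0\leq\xi\leq 1$ be a smooth function supported in $\{|z|<s\}$ and equal to $1$ near $0$. For a constant $K$ to be fixed below, put $p_j=K\xi P_j$. For fixed $K$ we have, uniformly on $D$,
\begin{equation}\label{potential}
0\leq p_j=o(1),\qquad -\Delta_zp_j=K\varrho_j+o(1).
\end{equation}

\emph{Step 2: the metrics.}
Define $g_j=e^{2a}|dz|^2+e^{2b}h$ by
\[
a=a_0-m\,v(x)w_j(z)+\chi(x)p_j(z),\qquad b=b_0+v(x)w_j(z).
\]
Properties (1)--(3) hold for large $j$ by construction. The point of this choice is that
\begin{equation}\label{cancel}
a+mb=a_0+mb_0+\chi p_j ,
\end{equation}
so that no second derivative of $w_j$ occurs in \eqref{scalar}.

Consider first a point with $z\in\supp w_j$ and $x\in\supp v$. There $\chi=1$ and $\varrho_j=1+|\nabla w_j|^2$. Take $j$ so large, depending on $K$, that the terms $o(1)$ in \eqref{potential} are at most $1$ in absolute value. Then $a$, $b$ and $E$ are bounded independently of $j$ and $K$, and $|\nabla_zb|^2\leq C\varrho_j$. By \eqref{scalar}, \eqref{potential} and \eqref{cancel},
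\[
R_{g_j}\geq e^{-2a}(2K-C)\varrho_j-C,
\]
with $C$ independent of $j$ and $K$. We fix $K$ so large that the right hand side is nonnegative.

Near any other point we have $a=a_0+\chi p_j$ and $b=b_0$. The function $\chi p_j$ and its first two $x$-derivatives tend to zero uniformly, and $-\Delta_z(\chi p_j)\geq -o(1)$. Hence \eqref{scalar} gives $R_{g_j}\geq R_{g_0}-o(1)$ there. This proves (4).
\end{proof}

\subsection{Radial projections}
We need to approximate radial projections by smooth diffeomorphisms.

\begin{lemma}\label{radial}
Let $\tau$ be a compact geodesic $d$-simplex in hyperbolic space, $d\geq2$, and let $1\leq q<d$. Let $\rho_\tau$ be the radial projection to $\partial\tau$ from an interior point.
\begin{enumerate}[(1)]
\item There is a constant $C$ such that every Borel function $f\geq 0$ on $\partial\tau$ satisfies
\[
\int_\tau|d\rho_\tau|^q\,f\circ\rho_\tau\leq C\int_{\partial\tau}f .
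\]
\item The map $\rho_\tau$ is a limit in $W^{1,q}$ of smooth diffeomorphisms of $\tau$. Each of them is joined to the identity by an isotopy with compact support in the interior of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By passing to the Klein model, we may assume that $\tau$ is a Euclidean simplex and that the center of projection is $0$. For $y\in\partial\tau$ and $0<t\leq1$, we have $\rho_\tau(ty)=y$ and $|d\rho_\tau|(ty)\leq C/t$. Part (1) follows because $\int_0^1t^{d-1-q}dt<\infty$.

For (2), let $B$ be a smooth convex body which contains $0$ in its interior and lies in the interior of $\tau$. Let $\gamma$ be its gauge function, so that $B=\{\gamma\leq1\}$. For small $\delta>0$, choose a smooth function $\lambda:[0,\infty)\to[0,\infty)$ with $\lambda'>0$ which is linear near $0$ and satisfies
\[
\lambda(0)=0,\qquad \lambda(\delta)=1-\delta,\qquad \lambda(t)=t\ \text{ for }t\geq1.
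\]
We may also require $\lambda'\leq2/\delta$ on $[0,2\delta]$ and $\lambda'\leq 2$ on $[2\delta,1]$. Then
\[
\varphi(x)=\lambda(\gamma(x))\frac{x}{\gamma(x)}
\]
is a smooth diffeomorphism supported in $B$. Replacing $\lambda(t)$ by $(1-s)t+s\lambda(t)$ gives the isotopy.

On $\{\gamma\leq2\delta\}$ we have $|d\varphi|\leq C/\delta$, so this set contributes $O(\delta^{d-q})$ to $\int|d\varphi|^q$. On $[2\delta,1]$ we have $|\lambda-1|\leq\delta$ and $\int(\lambda')^q\leq 2^{q-1}\delta$. Consequently, as $\delta\to0$, the maps $\varphi$ converge in $W^{1,q}$ to the map which equals $x/\gamma(x)$ on $B$ and $x$ on $\tau\setminus B$.

Now let $B$ exhaust $\tau$. The gauge functions are convex and converge uniformly on $\tau$ to the gauge function of $\tau$. Their gradients are therefore bounded and converge almost everywhere. Since $|x|^{-q}$ is integrable, the limit maps converge to $\rho_\tau$ in $W^{1,q}$. A diagonal sequence proves (2).
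\end{proof}

\section{Proof of main results}\label{proofs}

We treat the counterexamples on closed manifolds first, then the lower bound in codimension one, and finally the noncompact case. If $g$ is a metric on the target of a map $f$, then $|df|_g$ denotes the operator norm of $df$ from $g_0$ to $g$.

\subsection{Proof of Theorem \ref{flexible}}
It is enough to prove the following statement, and then to take $g=\Phi^*\bar g$, for which $|g|=|d\Phi|_{\bar g}^2$.

\begin{theorem}
Let $(N^n,g_0)$ be a closed hyperbolic manifold, $n\geq3$, and let $1\leq q<n-1$ and $\epsilon>0$. There are a smooth metric $\bar g$ and a diffeomorphism $\Phi$ of $N$, isotopic to the identity, such that
\[
R_{\bar g}\geq-n(n-1),\qquad \Vol(N,\bar g)\leq(1+\epsilon)\Vol(N,g_0),\qquad\int_N|d\Phi|^q_{\bar g}\,dV_{g_0}<\epsilon .
\]
\end{theorem}

\begin{proof}
Fix a geodesic triangulation of $N$ with skeleta $N^{(k)}$, and fix a center in each simplex of dimension $n-1$ or $n$. Below, $C$ depends only on these choices and on $q$, and all integrals are taken with respect to $g_0$. Let $\delta>0$.

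\emph{Step 1: the metric.}
On each open $(n-2)$-simplex choose a smooth compactly supported function $v\leq0$, very negative outside a set of small measure, so that
\begin{equation}\label{small}
\int_{N^{(n-2)}}e^{qv}<\delta .
\end{equation}
The supports have pairwise disjoint neighborhoods which lift isometrically to $\Hy^n$, and each of which meets $N^{(n-2)}$ only in its own simplex. Apply Proposition \ref{drawstring} in all of them. We obtain metrics $g_j$ on $N$ with $R_{g_j}\geq-n(n-1)-o(1)$. By property (3) and dominated convergence, $\Vol(N,g_j)\to\Vol(N,g_0)$.

Take $j$ large and multiply $g_j$ by a constant slightly greater than $1$. This gives a metric $\bar g$ which satisfies the required curvature and volume bounds, and for which
\begin{equation}\label{onskeleton}
\bar g\leq 4e^{2v}g_0\quad\text{on vectors tangent to the open $(n-2)$-simplices.}
\end{equation}
From now on $\bar g$ is fixed.

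\emph{Step 2: the simplices of dimension $n-1$.}
Let $\tau$ be such a simplex. At almost every point, the image of $d\rho_\tau$ is tangent to an open $(n-2)$-simplex. By \eqref{onskeleton} and Lemma \ref{radial}(1), which applies because $q<n-1$,
\[
\int_\tau|d\rho_\tau|^q_{\bar g}\leq2^q\int_\tau|d\rho_\tau|^q_{g_0}\,e^{qv\circ\rho_\tau}\leq C\int_{\partial\tau}e^{qv}.
\]
Since $\bar g$ is a fixed smooth metric, the functional $\varphi\mapsto\int_\tau|d\varphi|^q_{\bar g}$ is continuous on $W^{1,q}(\tau,\tau)$. Thus \eqref{small} and Lemma \ref{radial}(2) give diffeomorphisms $\varphi_\tau$ with
\[
\sum_\tau\int_\tau|d\varphi_\tau|^q_{\bar g}\leq C\delta .
\]

Let $\varphi_\tau^s$, $0\leq s\leq1$, be the isotopy from the identity to $\varphi_\tau$. In Fermi coordinates $(y,t)$ about $\tau$, extend $\varphi_\tau$ by
\[
(y,t)\longmapsto\big(\varphi_\tau^{\beta(t)}(y),t\big),
\]
where $0\leq\beta\leq1$ is a cutoff function with $\beta(0)=1$. If the support of $\beta$ is small, these extensions have disjoint supports, and each support meets $N^{(n-1)}$ only in $\tau$. Together they define a diffeomorphism $\Psi$ of $N$, isotopic to the identity, with
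\begin{equation}\label{faces}
\int_{N^{(n-1)}}\big|d(\Psi|_{N^{(n-1)}})\big|^q_{\bar g}\leq C\delta .
\end{equation}
We have no useful bound for the normal derivative of $\Psi$, and none is needed.

\emph{Step 3: the simplices of dimension $n$.}
Let $\sigma$ be such a simplex. The map $\Psi\circ\rho_\sigma$ depends only on $\Psi|_{\partial\sigma}$. Lemma \ref{radial}(1) and \eqref{faces} give
\[
\sum_\sigma\int_\sigma|d(\Psi\circ\rho_\sigma)|^q_{\bar g}\leq C\delta .
\]
Since $\Psi$ is now a fixed smooth map, the functional $\varphi\mapsto\int_\sigma|d(\Psi\circ\varphi)|^q_{\bar g}$ is continuous on $W^{1,q}(\sigma,\sigma)$. By Lemma \ref{radial}(2), the same bound holds, with a larger $C$, when each $\rho_\sigma$ is replaced by a suitable diffeomorphism $\varphi_\sigma$. These diffeomorphisms are supported in the interiors of the simplices. They therefore fit together to a smooth diffeomorphism $\varphi$ of $N$, isotopic to the identity.

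Put $\Phi=\Psi\circ\varphi$. Then $\int_N|d\Phi|^q_{\bar g}\leq C\delta$. Since $C$ is independent of $\delta$, the proof is complete.
\end{proof}

\subsection{Proof of Corollary \ref{counterexample}}
Let $\delta>0$. Apply Theorem \ref{flexible} with $q=n-2$. By H\"older's inequality, we obtain a metric $g$ with $R_g\geq-n(n-1)$ and
\begin{equation}\label{allk}
\int_N|g|^{k/2}\,dV_{g_0}<\delta\qquad\text{for all }1\leq k\leq n-2 .
\end{equation}
Since $J_g(P)\leq|g|^{k/2}$, we have $\mathcal{A}_k(g)<\delta/\Vol(N,g_0)$. This proves (1) when $\delta$ is small.

For (2) we average over small isotopies. Choose vector fields $X_1,\dots,X_l$ which span $TN$ at every point. For $a\in\R^l$, let $\psi_a$ be the time one flow of $\sum_i a_iX_i$. If $B\subset\R^l$ is a sufficiently small closed ball about $0$, then $\psi_a$ is $2$-Lipschitz for $g_0$ for all $a\in B$, and $a\mapsto\psi_a(x)$ is a submersion on $B$ for every $x\in N$.

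Let $\nu$ be a smooth probability measure supported in the interior of $B$. By compactness, the images of $\nu$ under the maps $a\mapsto\psi_a(x)$ have densities with respect to $dV_{g_0}$ which are bounded by one constant $C_0$. This constant does not depend on $g$.

Let $f:\Sigma^k\to N$ be smooth, and let $dV_f$ be the volume density of $f^*g_0$. By Fubini's theorem and \eqref{allk},
\begin{align*}
\int_B\Vol_g(\psi_a\circ f)\,d\nu(a)&\leq2^k\int_\Sigma\int_B|g|^{k/2}\big(\psi_a(f(y))\big)\,d\nu(a)\,dV_f(y)\\
&\leq 2^kC_0\,\delta\Vol_{g_0}(f).
\end{align*}
If $2^nC_0\delta\leq\epsilon$, then some map $f'=\psi_a\circ f$ has the required property. \qed

\subsection{Proof of Theorem \ref{rigid}}
Put
\[
c_n=\frac{a_{n-1}}{v_{n-1}}\big(n(n-1)\big)^{-(n-1)/2}.
\]
In particular, $c_4=(6/12)^{3/2}=2^{-3/2}$. We first prove the estimate for a single hypersurface.

\begin{theorem}\label{single}
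Let $(N^n,g_0)$ be a closed hyperbolic manifold, $4\leq n\leq7$, and let $Z$ be a closed immersed hypersurface which is totally geodesic for $g_0$. If $R_g\geq-n(n-1)$, then $\Vol_g(Z)\geq c_n\Vol_{g_0}(Z)$.
\end{theorem}

\begin{proof}
We may assume that $Z$ is connected. After replacing it by a finite cover, we may also assume that it is oriented and two-sided. The cover of $N$ associated with $\pi_1(Z)$ is $Z\times\R$, with $g_0=\cosh^2(s)\,g_Z+ds^2$. The lift of $g$ has bounded geometry and satisfies $g\geq c\,g_0$ for some $c>0$.

For large $\ell$, consider the closed manifold $Z\times(\R/4\ell\Z)$, with $-2\ell\leq s\leq2\ell$. By a partition of unity, choose a metric $g_\ell$ on it which equals $g$ on $\{|s|\leq\ell\}$ and satisfies
\begin{equation}\label{projection}
g_\ell\geq c\cosh^2\big(\min\{|s|,\ell\}\big)\,g_Z
\end{equation}
as quadratic forms. Minimize mass in the integral homology class of $Z\times\{0\}$. Since $n\leq7$, a minimizer has the form $\sum_i m_i\Sigma_i$, where the $m_i$ are positive integers and the $\Sigma_i$ are smooth closed connected oriented stable minimal hypersurfaces \cite{Federer}. Let $k_i$ be the degree of the projection $\Sigma_i\to Z$. Then
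\[
\sum_i m_i\Vol_{g_\ell}(\Sigma_i)\leq\Vol_g(Z),\qquad\sum_i m_ik_i=1 .
\]
Fix a component $\Sigma=\Sigma_i$ with $k_i\neq0$.

If $\Sigma\subset\{|s|\geq s_0\}$ with $s_0\leq\ell$, then \eqref{projection} gives
\[
\Vol_g(Z)\geq\Vol_{g_\ell}(\Sigma)\geq(c\cosh^2s_0)^{(n-1)/2}\Vol_{g_0}(Z).
\]
Hence $\Sigma$ meets $\{|s|\leq s_0\}$ for some $s_0$ independent of $\ell$.

By the monotonicity formula and bounded geometry, there are $r,\theta>0$ independent of $\ell$ with the following property: every ball of radius $r$ centered on $\Sigma\cap\{|s|\leq\ell-1\}$ contains a part of $\Sigma$ of volume at least $\theta$. Since $\Sigma$ is connected and has volume at most $\Vol_g(Z)$, it lies in $\{|s|<\ell-1\}$ when $\ell$ is large. In this region $g_\ell=g$. Lemma \ref{stable} and the inequality $\|\Sigma\|\geq\|Z\|$ now yield
\[
\Vol_g(Z)\geq\Vol_g(\Sigma)\geq\big(n(n-1)\big)^{-(n-1)/2}a_{n-1}\|Z\|=c_n\Vol_{g_0}(Z).\qedhere
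\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $Z_j$ be pairwise distinct closed immersed totally geodesic hypersurfaces of $N$. Push the normalized $g_0$-volume of $Z_j$ forward to $\Gr_{n-1}(N)$ by the tangent planes. By the theorem of Mozes and Shah \cite{MS}, applied to the subgroup $SO_0(n-1,1)\subset SO_0(n,1)$, whose Lie algebra is maximal, these measures converge weakly to $\mu$. The function $J_g$ is continuous. Therefore, by Theorem \ref{single},
\[
\mathcal{A}_{n-1}(g)=\lim_{j\to\infty}\frac{\Vol_g(Z_j)}{\Vol_{g_0}(Z_j)}\geq c_n .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{noncompact}}
Write $\Hy^n=\R^{n-1}\times\R$ with $g_0=e^{-2t}|dx|^2+dt^2$, and put $T=\log2$. The map $\Theta(x,t)=(2x,t+T)$ is an isometry. The slab $\R^{n-1}\times[0,T]$ is a fundamental domain for it.

Fix a smooth $\Z^{n-1}$-periodic partition of unity $\chi_1,\dots,\chi_l$ on $\R^{n-1}$ such that each $\chi_i$ is supported in the translates of one small ball. By collapsing this ball, we find smooth maps $S_i:\R^{n-1}\to\R^{n-1}$ which commute with integer translations and send $\supp\chi_i$ into a single orbit $y_i+\Z^{n-1}$. After adding generic constants to the $S_i$, we may assume that
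\begin{equation}\label{generic}
y_i-y_j\notin\Z^{n-1}\ \text{ for }i\neq j,\qquad 2y_i-y_j\notin\Z^{n-1}\ \text{ for all }i,j .
\end{equation}
These choices depend only on $n$. Now let $\delta>0$ and conjugate them by the dilation with factor $\delta$, keeping the notation. The period lattice becomes $\delta\Z^{n-1}$, and $|S_i(x)-x|\leq C_n\delta$.

\emph{Step 1: the metric.}
Consider the vertical segments $\{y\}\times[0,T]$ with $y\in\bigcup_i(y_i+\delta\Z^{n-1})$, together with their images under all powers of $\Theta$. They are congruent geodesic segments. By \eqref{generic} and periodicity, their mutual distances have a positive lower bound.

Let $L>0$. Place one segment in a totally geodesic submanifold $Y$ of codimension two. Apply Proposition \ref{drawstring} in a small neighborhood of the segment, with $v=-L$ along it. Copy the resulting metric to the other segments in the slab by horizontal translations, and then to all slabs by the powers of $\Theta$. Taking $j$ large and rescaling slightly, we obtain a smooth metric $g$ with
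\[
R_g\geq-n(n-1),\qquad e^{-2L}g_0\leq g\leq4e^{2(n-2)L}g_0,
\]
and with $|\partial_t|_g\leq2e^{-L}$ along all the segments. This metric is complete and invariant under $\Theta$.

\emph{Step 2: sweeping out the slab.}
For $x\in\R^{n-1}$, put $t_0(x)=0$ and $t_i(x)=T(\chi_1(x)+\dots+\chi_i(x))$. Join $(x,0)$ to $(x,T)$ by the polygonal path which, for $i=1,\dots,l$ in turn, makes the three moves
\[
(x,t_{i-1}(x))\ \to\ (S_i(x),t_{i-1}(x))\ \to\ (S_i(x),t_i(x))\ \to\ (x,t_i(x)).
\]
Perform each move in a time interval of length $T/(3l)$, using a fixed smooth parametrization which is constant near both ends. Denote the resulting path by $t\mapsto F(x,t)$, $0\leq t\leq T$.

We have $F(x,t)=(x,0)$ for $t$ near $0$ and $F(x,t)=(x,T)$ for $t$ near $T$. Hence $F$ extends to a smooth map $\Hy^n\to\Hy^n$ which commutes with $\Theta$. It is at bounded distance from the identity, so it is proper and has degree one.

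The horizontal moves have $g_0$-speed at most $C_n\delta$. The $i$-th vertical move is constant unless $\chi_i(x)>0$, and in that case it takes place on one of the segments. Therefore
\[
|dF(\partial_t)|_g\leq C_n\big(e^{-L}+\delta e^{(n-2)L}\big)
\]
on the slab, and hence everywhere by equivariance. Choose first $L$ and then $\delta$ so that the right hand side is at most $\epsilon/2$.

\emph{Step 3: horizontal rescaling.}
By periodicity on the slab and equivariance, $|dF|_g\leq\Lambda$ for some finite $\Lambda$. For $\kappa>0$, let $H_\kappa(x,t)=(\kappa x,t)$. This is an orientation preserving diffeomorphism of $\Hy^n$. Its differential preserves $\partial_t$ and multiplies the $g_0$-length of horizontal vectors by $\kappa$. Thus $F\circ H_\kappa$ is smooth, proper and of degree one, and
\[
|d(F\circ H_\kappa)|_g\leq\frac\epsilon2+\kappa\Lambda\leq\epsilon
\]
when $\kappa$ is small. \qed

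\end{document}
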